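\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bH}{\mathbf H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\dd}{\mathrm d}

\title{Scaling limits for quadrangulations and Brownian surfaces\\ of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a uniform bipartite quadrangulation with $n$ faces and genus $g$, where $g\to\infty$ and $g/n\to0$, with no other restriction. We prove that, seen from its root and with distances rescaled by $(g/n)^{1/4}$, it converges to the hyperbolic Brownian plane. We deduce that the Brownian surface of genus $g$ and area $5g/4$, seen from a typical point, has the same limit as $g\to\infty$. The proof compares a peeling exploration of the quadrangulation with an exponential tilt of the planar one. It also gives a coupling in total variation with an infinite hyperbolic quadrangulation.
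\end{abstract}
\tableofcontents

\section{Introduction}

Brownian surfaces are the random compact metric spaces that describe large uniform maps of a fixed genus. They were obtained as scaling limits by Le Gall \cite{LG13} and Miermont \cite{Mie13} for the sphere, and by Bettinelli and Miermont \cite{BM} in every genus. Our subject is their geometry, and that of the underlying maps, when the genus tends to infinity.

Let $\bQ_{n,g}$ be a uniform rooted bipartite quadrangulation with $n$ faces and genus $g$. Two regimes are well understood. When $g$ is fixed, distances are of order $n^{1/4}$ and the limit is a Brownian surface. When $g/n$ converges in $[0,1/2)$, Budzinski and Louf \cite{BL21,BL22} proved that balls of \emph{fixed} radius converge to those of an infinite planar map. This map is hyperbolic if the limit of $g/n$ is positive, and it is the uniform infinite planar quadrangulation (UIPQ) otherwise. Lions \cite{Lio} recently treated triangulations with boundaries from this local point of view.

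When $1\ll g\ll n$, a third scale appears. There are about $n/g$ faces per handle, so the genus should start to affect the geometry at distances of order $(n/g)^{1/4}$. The natural candidate for the limit at this scale is the \emph{hyperbolic Brownian plane} $\cP^h$. Budzinski \cite{Bud} constructed it as a near-critical limit of the hyperbolic triangulations of Curien \cite{Cur16}, and its appearance in high genus has been expected since \cite{Bud,BL21}. The local limit theorems give no information here, because the balls involved contain a diverging number of faces. An intermediate regime was studied by Janson and Louf \cite{JL} for maps with a single face. For quadrangulations or triangulations we know of no proof in any part of the regime, even when $n\to\infty$ is taken before $g\to\infty$.

In this article we solve the problem for quadrangulations in the whole range $1\ll g\ll n$. Let us describe the results informally. Write $d_{\rm gr}$ for the graph distance and $\mathrm{Vol}$ for the counting measure on vertices. In Theorem \ref{th:main} we prove that, as soon as $g\to\infty$ and $g/n\to0$,
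$$\Big(\bQ_{n,g},\ \Big(\frac{45g}{32n}\Big)^{1/4}d_{\rm gr},\ \frac{5g}{4n}\,\mathrm{Vol}\Big)\xrightarrow{(d)}\cP^h$$
in the local Gromov--Hausdorff--Prokhorov topology, the map being pointed at its root. In Corollary \ref{cor:surfaces} we deduce that the Brownian surface $\mathbf S_g$ of genus $g$ and area $5g/4$, pointed according to its volume measure, satisfies
$$\mathbf S_g\xrightarrow[g\to\infty]{(d)}\cP^h .$$
Both statements come from a stronger discrete one, Theorem \ref{th:TV}. Up to any constant multiple of the radius $(n/g)^{1/4}$, the ball of $\bQ_{n,g}$ can be made \emph{equal} with high probability to the ball of an explicit infinite hyperbolic quadrangulation.

Our strategy has points in common with the work of Mourichoux and Riera \cite{MR}. They explore the Brownian half-plane through a large number of small peeling steps. They show that the swallowed boundary lengths and volumes have a limit which is the same for every exploration rule, with Laplace exponent proportional to
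$$\big(\lambda-\sqrt{\mu/2}\big)\sqrt{\lambda+\sqrt{2\mu}} .$$
They also control the explored region at a given scale by stopping at the first step that swallows too much. The exponent vanishes at $(\lambda,\mu)=(1,2)$, and the corresponding tilt $\exp(\text{length}-2\,\text{volume})$ is the exponential factor in the definition of $\cP^h$. We show that high genus produces exactly this tilt. To do so we follow the perimeter and the volume over the roughly $(n/g)^{3/4}$ steps needed to reach the relevant scale, and we stop at the first step that swallows a large volume or meets the topology. Since the exploration rule is irrelevant, we can make all estimates at hitting times of the perimeter and only afterwards explore metric balls. We run this scheme on the maps themselves, with the peeling process of Budd \cite{Budd}, so no theorem of \cite{MR} is invoked.

Several ideas are borrowed. Budzinski and Louf \cite{BL21,BL22} already used integrable recursions to rule out non-planar peeling steps. The decomposition into schemes is that of Chapuy, Marcus and Schaeffer \cite{CMS}. Section \ref{sec:scaling} adapts to quadrangulations the argument of \cite{Bud}. The new difficulty is that errors must be summed over a diverging number of steps, at a fixed value of $n$. We handle it with a bound on non-planar configurations that has the right order in $n/g$, and with an approximate convexity, in the number of faces, of the number of maps with a boundary.

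We do not obtain a rate of convergence. We also do not treat triangulations, for which a substitute for the formulas of Section \ref{sec:labeled} would be needed.

\subsubsection*{Organisation of this paper}
Sections \ref{sec:prelim} and \ref{sec:HBP} collect known results on enumeration and on the Brownian plane. Hyperbolic quadrangulations and their peeling are presented in Section \ref{sec:peeling}, and their scaling limit is found in Section \ref{sec:scaling}. Section \ref{sec:estimates} contains the estimates on closed maps of high genus, which are applied in Section \ref{sec:boundary} to maps with a boundary. The main results are proved in Section \ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

Maps are connected and drawn on closed oriented surfaces, and quadrangulations are always bipartite. The letter $C$ denotes a universal constant which may change from line to line.

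\subsection{Quadrangulations with a boundary}

A \emph{quadrangulation with a boundary} is a rooted bipartite map whose root face has degree $2p$ and whose other faces have degree $4$. The boundary need not be simple. We call $p$ the \emph{half-perimeter}, and the number of other faces the \emph{size}. Let $W_g^p(m)$ be the number of such maps with genus $g$ and size $m$. The map with no edge is the only one with $p=0$. Opening the root edge into a $2$-gon shows that $Q_g(m):=W_g^1(m)$ counts rooted quadrangulations with $m$ faces.

Tutte's formula and the theorem of Bender and Canfield \cite{BC} state that, for fixed $g$ and some $\tau_g>0$,
\begin{equation}\label{eq:BC}
Q_0(m)=\frac{2\cdot3^m(2m)!}{m!\,(m+2)!},\qquad Q_g(m)\underset{m\to\infty}{\sim}\tau_g\,m^{5(g-1)/2}\,12^m .
\end{equation}
Carrell and Chapuy \cite{CC} proved that, for $m\geq1$,
\begin{equation}\label{eq:CC}
\begin{split}
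(m+1)Q_g(m)={}&4(2m-1)Q_g(m-1)+(2m-3)(m-1)(2m-1)Q_{g-1}(m-2)\\
&+3\sum_{k+l=m-2}\ \sum_{g_1+g_2=g}(2k+1)(2l+1)Q_{g_1}(k)Q_{g_2}(l).
\end{split}
\end{equation}

To each $\delta\geq0$ we attach the parameters
$$t=\frac{e^{-\delta}}{12},\qquad R=\frac{2}{1+\sqrt{1-12t}},\qquad \kappa=tR^2,\qquad \omega=R\Big(1+\frac1\kappa\Big),$$
and we define $\theta\geq0$ by $1+2\cosh\theta=1/\kappa$. Then $R=1+3\kappa$ and $\omega\geq4R$. As $\delta\to0$,
\begin{equation}\label{eq:exp}
\frac R2=1-\sqrt\delta+O(\delta),\quad 3\kappa=1-2\sqrt\delta+O(\delta),\quad \frac\omega8=1+\frac{\sqrt\delta}2+O(\delta),\quad \theta^2\sim6\sqrt\delta .
\end{equation}
Set $w_p=\sum_mW_0^p(m)t^m$ and $w(x)=\sum_pw_px^p$. It is classical (see \cite{BG}) that
\begin{equation}\label{eq:disk}
w(x)=(1+z)(1-\kappa z),\qquad\text{where}\quad x=\frac{z}{R(1+z)^2}.
\end{equation}

\subsection{From labeled maps to enumeration formulas}\label{sec:labeled}

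A map is \emph{labeled} if its vertices carry integers, given up to a common shift, which differ by at most $1$ along each edge. The series $R$ counts labeled plane trees by edges, and Lagrange inversion gives
$$[t^N]R^r=3^N\frac{r}{2N+r}\binom{2N+r}{N}.$$

Quadrangulations of genus $g$ with $m$ faces and a marked vertex are in bijection with labeled one-face maps of genus $g$ with $m$ edges \cite{CMS}. For $g\geq1$, removing leaves repeatedly from the latter leaves a \emph{core}. If the core has $\ell$ edges, the map is recovered by grafting a labeled tree in each of its $2\ell$ corners. Let $c_g(\ell)$ be $3^{-\ell}$ times the number of labeled cores with $\ell$ edges, each weighted by the inverse of its number of automorphisms. A quadrangulation has $m+2-2g$ vertices and $4m$ oriented edges, so
\begin{equation}\label{eq:core}
Q_g(m)=\frac{4\cdot3^m}{m+2-2g}\sum_{\ell}\ell\,c_g(\ell)\binom{2m}{m-\ell}.
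\end{equation}
Equivalently, setting $\Gamma_g(u)=\sum_\ell c_g(\ell)e^{-u\ell}$, we have
\begin{equation}\label{eq:Gamma}
\sum_m\frac{m+2-2g}{4m}\,Q_g(m)\,t^m=\Gamma_g(u)\qquad\text{when }e^{-u}=3\kappa .
\end{equation}

For quadrangulations with a boundary we use the bijection of \cite{BDG}, extended to every genus in \cite{Cha09}. Such a map has $m+p+1-2g$ vertices. Once a vertex is marked, it is encoded by a labeled one-face map made of $m$ edges as above and of one additional star with $p$ branches, which represents the boundary. We prune all the leaves that are not attached to the star. This leaves a core with some number $\ell$ of ordinary edges and $2\ell+p$ corners in which trees can be grafted. Hence there are numbers $c_{g,p}(\ell)\geq0$, \emph{not depending on $m$}, such that
\begin{equation}\label{eq:coreb}
W_g^p(m)=\frac{3^m}{(m+p+1-2g)(2m+p)}\sum_\ell c_{g,p}(\ell)\binom{2m+p}{m-\ell}.
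\end{equation}

To use these formulas, set $\beta^p_\ell(m)=(3t)^m\binom{2m+p}{m-\ell}$. For $m\geq\ell$ we have
\begin{equation}\label{eq:beta}
\frac{\beta^p_\ell(m+1)}{\beta^p_\ell(m)}=e^{-\delta}\,\frac{1-1/(2\mu)}{1-(\ell+p/2)^2/\mu^2},\qquad\text{where }\mu=m+1+\frac p2 .
\end{equation}

\section{The hyperbolic Brownian plane}\label{sec:HBP}

Pointed measure metric spaces are compared in the local Gromov--Hausdorff--Prokhorov (GHP) topology. For a rooted quadrangulation $q$ and $a>0$, let $\Theta_a(q)$ be its vertex set, pointed at the origin of the root edge, with distance $(9/(8a))^{1/4}d_{\rm gr}$ and measure $a^{-1}\mathrm{Vol}$. We write $B_\rho$ for the closed ball of radius $\rho$ around the distinguished point.

Let $\cP$ be the Brownian plane \cite{CLG14}. Its hull $B_r^\bullet(\cP)$ is the union of $B_r(\cP)$ and of the bounded components of its complement. This set is compact. We denote by $\cV_r$ its volume and by $\cZ_r$ its boundary length, as defined in \cite{CLG16}. The following facts are proved there. The processes $\cV$ and $\cZ$ have no fixed discontinuity, and $\cZ_r$ has the Gamma law with shape $3/2$ and mean $r^2$. Moreover, with $c=\cosh(\sqrt2r)$ and $s=\sinh(\sqrt2r)$,
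$$\E\big[e^{-2\cV_r}\,\big|\,\cZ_r=z\big]=(\sqrt2r)^3\,\frac c{s^3}\,\exp\Big(-z\Big(1+\frac3{s^2}-\frac3{2r^2}\Big)\Big).$$
Introduce the function
$$\Phi(z)=e^z\int_0^1e^{-3zx^2}\,\dd x .$$
Integrating against the Gamma density, we find
\begin{equation}\label{eq:mean}
\E\big[e^{-2\cV_r}\Phi(\cZ_r)\big]=\frac c{s^3}\int_0^1(s^{-2}+x^2)^{-3/2}\,\dd x=1 .
\end{equation}
The \emph{hyperbolic Brownian plane} \cite{Bud} is the random pointed measure metric space $\cP^h$ such that, for $r>2\rho>0$ and every bounded measurable $F$,
\begin{equation}\label{eq:HBP}
\E\big[F(B_\rho(\cP^h))\big]=\E\big[F(B_\rho(\cP))\,e^{-2\cV_r}\,\Phi(\cZ_r)\big].
\end{equation}

\section{Peeling exploration of hyperbolic quadrangulations}\label{sec:peeling}

An \emph{explored map} is a finite rooted planar map $\fe$ whose faces are quadrangles, except for one \emph{hole} with a simple boundary. We write $|\fe|$ for its number of quadrangles and $2p(\fe)$ for the degree of the hole. The notation $\fe\subset q$ means that $q$ is obtained by gluing a quadrangulation with a boundary into the hole. This \emph{filling} is then unique \cite{Budd,Cur23}. In particular,
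\begin{equation}\label{eq:Markovn}
\P(\fe\subset\bQ_{n,g})=W_g^{p(\fe)}(n-|\fe|)\big/Q_g(n).
\end{equation}

For $p\geq1$, set
$$h_\delta(p)=\omega^{p-1}\,\bar h(p),\qquad \bar h(p)=\sum_{i=0}^{p-1}\binom{2i}i\Big(\frac R\omega\Big)^i\leq2\sqrt p .$$
The generating function of $h_\delta$ is $H(x)=x(1-\omega x)^{-1}(1-4Rx)^{-1/2}$. Using the variable $z$ of \eqref{eq:disk}, one checks that
\begin{equation}\label{eq:H}
t-x+2x^2w(x)=\frac{tx}{H(x)},\qquad H(x)\,\frac{\dd x}x=\frac{\dd z}{R\,(1-2z\cosh\theta+z^2)} .
\end{equation}
The first identity says that $h_\delta(p)=t\,h_\delta(p+1)+2\sum_{j\leq p-2}w_j\,h_\delta(p-1-j)$. Taken at $x=1/\omega$, it also shows that
$$\nu(1)=t\omega,\qquad \nu(-j-1)=2w_j\,\omega^{-j-1}\quad(j\geq0)$$
is a probability measure on $\mathbb Z$. By \cite{BL22} (see also \cite{Cur23}), there is a random infinite one-ended planar quadrangulation $\bH_\delta$ such that, for every explored map $\fe$,
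\begin{equation}\label{eq:Markov}
\P(\fe\subset\bH_\delta)=t^{|\fe|}\,h_\delta(p(\fe)).
\end{equation}
Given $\fe\subset\bH_\delta$, the law of the filling depends only on $p(\fe)$. The map $\bH_0$ is the UIPQ.

A peeling exploration starts from the $2$-gon. At each step it selects an edge of the hole, according to a rule that depends only on the explored map. There are two possible outcomes.
\begin{itemize}
\item A new quadrangle is found behind this edge.
\item The edge is glued to another edge of the hole. The hole splits in two, and we reveal the part which is filled by a finite map.
\end{itemize}
Let $P_k$ be the half-perimeter and $V_k$ the number of quadrangles after $k$ steps. Whatever the rule, $(P_k,V_k)$ is a Markov chain started at $(1,0)$, which goes from $(p,v)$ to
\begin{equation}\label{eq:chain}
\begin{cases}
(p+1,\,v+1)&\text{with probability }\ t\,h_\delta(p+1)/h_\delta(p),\\
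(p-1-j,\,v+i)&\text{with probability }\ 2W_0^j(i)\,t^i\,h_\delta(p-1-j)/h_\delta(p),\quad 0\leq j\leq p-2 .
\end{cases}
\end{equation}
Let $T_p$ be the hitting time of $p$ by $(P_k)$. It has finite mean, because the only upward step is $+1$ and this step always has positive probability.

\begin{lemma}\label{lem:chain}
\begin{enumerate}
\item[(i)] For every $L>0$, the variables $\delta V_{T_p}$, for $\delta\in(0,1]$ and $p\leq L/\sqrt\delta$, are tight.
\item[(ii)] For every $K>0$, we have $\lim_{L\to\infty}\limsup_{\delta\to0}\P\big(\delta V_{T_{\lfloor L/\sqrt\delta\rfloor}}\leq K\big)=0$.
\item[(iii)] For $\delta$ small enough and every $q\geq1$, we have $\sum_k\P(P_k=q)\leq2\bar h(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing the probabilities of a trajectory stopped at $T_p$ for two parameters $\delta$ and $\delta'$, we get
$$\E\big[e^{(\delta-\delta')V_{T_p}}\big]=h_\delta(p)/h_{\delta'}(p).$$
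For $\delta'=0$ the right-hand side is at most $(\omega/8)^{p-1}\leq e^{Cp\sqrt\delta}$, which gives (i). If $p\sqrt\delta\to L$, then \eqref{eq:exp} and a Riemann sum give $h_\delta(p)/h_0(p)\to\Phi(L/2)$. Taking $\delta'=2\delta$, we obtain $\E[e^{-\delta V_{T_p}}]\to\Phi(L/2)/\Phi(L/\sqrt2)$. This tends to $0$ as $L\to\infty$, which gives (ii).

For (iii), let $S$ be a random walk with step law $\nu$ started at $0$. By \eqref{eq:chain} and time reversal,
$$\P(P_k=q)=\bar h(q)\,\P\Big(S_k=q-1,\ \min_{i\leq k}S_i\geq0\Big)=\bar h(q)\,\P\Big(S_k=q-1=\max_{i\leq k}S_i\Big).$$
Each time the last event occurs, the walk moves up with probability $t\omega$, and the event then never occurs again. The sum over $k$ is thus at most $\bar h(q)/(t\omega)$, and $t\omega\to2/3$.
\end{proof}

\section{Scaling limit of $\bH_\delta$}\label{sec:scaling}

For an integer $k\geq1$, the hull $B_k^\bullet(\bH_\delta)$ consists of the faces incident to a vertex at distance at most $k-1$ from the root vertex, together with the finite components of the complement. It is an explored map whose filling has a simple boundary. The aim of this section is the following analogue for quadrangulations of the main result of \cite{Bud}.

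\begin{proposition}\label{prop:scaling}
As $\delta\to0$, the space $\Theta_{2/\delta}(\bH_\delta)$ converges in distribution to $\cP^h$. Moreover, for every $r>0$, the variables $\delta\,|B^\bullet_{\lceil r\delta^{-1/4}\rceil}(\bH_\delta)|$ are tight as $\delta\to0$.
\end{proposition}

We first compute the density of a hull with respect to the UIPQ. Let $\hat h_\delta(p)$ be $h_\delta(p)$ times the probability that the filling of a hole of half-perimeter $p$ has a simple boundary. If $\fe$ is a possible value of the hull, the hull equals $\fe$ exactly when $\fe\subset\bH_\delta$ with a simple filling. Therefore
\begin{equation}\label{eq:hull}
\P\big(B_k^\bullet(\bH_\delta)=\fe\big)=t^{|\fe|}\,\hat h_\delta(p(\fe)).
\end{equation}

\begin{lemma}\label{lem:simple}
If $\delta\to0$ and $\frac32p\sqrt\delta\to\zeta\in(0,\infty)$, then $\hat h_\delta(p)/\hat h_0(p)\to\Phi(\zeta)$.
\end{lemma}

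\begin{proof}
A filling of half-perimeter $p$ consists of an infinite component with a simple boundary, say of length $2k$, and of a finite quadrangulation with a boundary attached at each of its $2k$ boundary vertices. Prescribing these finite parts amounts to prescribing a larger explored map with a simple filling. We apply \eqref{eq:Markov} and account for the $2p$ and $2k$ positions of the two roots. This gives
$$\sum_p\frac{h_\delta(p)}p\,x^p=\sum_k\frac{\hat h_\delta(k)}k\,y^k,\qquad y=x\,w(x)^2=\frac{z(1-\kappa z)^2}R .$$
Hence $\hat h_\delta(p)$ is the residue at $0$ of $y^{-p}H(x)\,\dd x/x$. By \eqref{eq:H},
$$\hat h_\delta(p)=R^{p-1}[z^{p-1}]\frac{(1-\kappa z)^{-2p}}{1-2z\cosh\theta+z^2}=\frac{R^{p-1}}{(1-\kappa)^{2p}}\ \E\Big[\frac{\sinh(\theta(p-X)_+)}{\sinh\theta}\Big],$$
where $X$ is negative binomial, with $\E[z^X]=((1-\kappa)/(1-\kappa z))^{2p}$. For $\delta=0$, the last ratio is read as $(p-X)_+$.

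By \eqref{eq:exp}, the prefactor divided by its value at $\delta=0$ tends to $e^{-2\zeta}$. For both parameters $\delta$ and $0$, the variable $X$ has mean $p+O(1)$ and variance equivalent to $3p/2$. In both cases, with $\theta=\theta(\delta)$, the variable $\theta(p-X)$ converges together with its exponential moments to a centered Gaussian variable $G$ of variance $6\zeta$. The limit we seek is therefore
$$e^{-2\zeta}\,\frac{\E[\sinh G_+]}{\E[G_+]}=e^{-2\zeta}\,e^{3\zeta}\int_0^1e^{-3\zeta x^2}\dd x=\Phi(\zeta).\qedhere$$
\end{proof}

Next, let $\fe_r^a$ be the hull of the UIPQ with radius $\lceil(8a/9)^{1/4}r\rceil$, and set
$$\cZ_r^a=\frac{3\,p(\fe_r^a)}{\sqrt{2a}},\qquad \cV_r^a=\frac{|\fe_r^a|}a .$$
We rely on two known convergences in distribution as $a\to\infty$.
\begin{itemize}
\item The space $\Theta_a(\bH_0)$ converges to $\cP$. This is proved in \cite{CLG14}. The measures are included by combining the couplings of that paper with the GHP convergence of finite quadrangulations \cite[Theorem 7]{LG19}.
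\item The process $(\cZ^a,\cV^a)$ converges to $(\cZ,\cV)$ in the Skorokhod sense. This is \cite[Theorem 2 and Section 6.2]{CLG17}, written in our units.
\end{itemize}

\begin{lemma}\label{lem:joint}
These two convergences hold jointly, $(\cZ,\cV)$ being the hull process of the limit $\cP$.
\end{lemma}

\begin{proof}
Consider a subsequential limit $(\cP,\widetilde\cZ,\widetilde\cV)$. We may assume that the convergence is almost sure and that all the spaces are embedded in a common one. Fix $r'<r$, and choose $\rho$ such that $B_{r'}^\bullet(\cP)\subset B_\rho(\cP)$.

Suppose that vertices $x_a$ outside $\fe_r^a$ accumulate at a point $x\in B_{r'}^\bullet(\cP)$. Each $x_a$ is joined to infinity by a path that stays at rescaled distance at least $r$ from the root. In the limit, we obtain chains with arbitrarily small steps from $x$ to the complement of $B_\rho(\cP)$, whose points are at distance at least $(r+r')/2$ from the root. Since $\cP$ is geodesic, such a chain can be completed into a path avoiding $B_{r'}(\cP)$. This contradicts $x\in B_{r'}^\bullet(\cP)$.

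So, for some $\varepsilon>0$ and all large $a$, the hull $\fe_r^a$ contains every vertex within distance $\varepsilon$ of $B_{r'}^\bullet(\cP)$. It has $|\fe_r^a|+O(\sqrt a)$ vertices, and thus $\widetilde\cV_r\geq\cV_{r'}$. Letting $r'\uparrow r$ gives $\widetilde\cV_r\geq\cV_r$ almost surely. These variables have the same law, so $\widetilde\cV=\cV$.

Finally, $\cZ$ is a measurable function of $\cV$, as observed in \cite{Bud}. Indeed, by the description of the jumps in \cite{CLG16}, the number of jumps of $\cV$ larger than $\eta$ in $[r_1,r_2]$, multiplied by $\eta^{3/4}$, converges as $\eta\to0$ to a constant times $\int_{r_1}^{r_2}\cZ_r\,\dd r$. Since $(\widetilde\cZ,\widetilde\cV)$ has the law of $(\cZ,\cV)$, we conclude that $\widetilde\cZ=\cZ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scaling}]
Take $a=2/\delta$ and $r>2\rho$. For large $a$, the ball of rescaled radius $\rho$, with its distances, is determined by the hull of rescaled radius $r$. By \eqref{eq:hull}, the density of this hull in $\bH_\delta$ with respect to $\bH_0$ is
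$$e^{-2\cV_r^a}\ \hat h_\delta(p(\fe_r^a))\big/\hat h_0(p(\fe_r^a)).$$
By Lemmas \ref{lem:simple} and \ref{lem:joint}, it converges to $e^{-2\cV_r}\Phi(\cZ_r)$, jointly with $\Theta_a(\bH_0)$ and $\cV_r^a$. These densities have mean one, and so does their limit by \eqref{eq:mean}. They are therefore uniformly integrable. This gives the tightness of the volume. It also gives the convergence of the ball to the law \eqref{eq:HBP} for all but countably many $\rho$, which implies local GHP convergence.
\end{proof}

\section{Intermediate estimates in high genus}\label{sec:estimates}

\begin{center}
From now on, $(n,g)$ follows a sequence with $g\to\infty$ and $g/n\to0$, and $\delta:=5g/(2n)$.
\end{center}
Thus $\delta\to0$ and $1/\delta=o(n)$. We write $h=h_\delta$. An estimate is said to hold \emph{uniformly on windows} if, for each fixed $K$, it holds uniformly in $|m-n|\leq K/\delta$ and $1\leq p\leq K/\sqrt\delta$.

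\subsection{Control of the ratios}

The value of $\delta$ is dictated by the following result.

\begin{proposition}\label{prop:ratio}
Uniformly on windows, $t^mQ_g(m)\sim t^nQ_g(n)$.
\end{proposition}

We begin with rough bounds on the generating function of cores.

\begin{lemma}\label{lem:Gamma}
For all $j\geq1$ and $u\in(0,1]$, we have $\Gamma_j(u)\leq C^jj^{2j}u^{-(5j-3)}$. Moreover, if $g\to\infty$, $u\to0$ and $b>0$ is fixed, then $\Gamma_g(bu)/\Gamma_g(u)=b^{-5g}e^{o(g)}$.
\end{lemma}

\begin{proof}
A \emph{scheme} is a one-face map with all degrees at least $3$. A scheme of genus $g$ with $k$ edges has $k+1-2g$ vertices. We have $k\leq6g-3$, with equality for cubic schemes. A labeled core is a scheme with integer labels on its vertices, whose edges are replaced by nonempty paths with increments in $\{-1,0,1\}$.

Give weight $e^{-u}/3$ to each step, and define $\theta$ by $1+2\cosh\theta=3e^u$. Then $\theta^2\sim3u$ as $u\to0$. The nonempty paths with total increment $i$ have weight
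$$\frac{3e^u}{2\sinh\theta}\,e^{-\theta|i|}-\mathbf 1_{\{i=0\}}=\frac3{2\theta}\,e^{-\theta|i|+O(\theta)},$$
uniformly in $i$ and $u\leq1$. For a scheme $S$, let $I_S$ be the integral of $\exp(-\sum_{\{v,v'\}}|x_v-x_{v'}|)$, where the sum is over the edges, one coordinate is fixed at $0$, and the others range over $\mathbb R$. Rounding real labels changes each difference by at most $1$. The sum over integer labels is therefore comparable to this integral, and we obtain
$$\Gamma_g(u)=e^{O(\theta g)}\sum_{k\leq6g-3}b_{g,k}\,\theta^{-(2k-2g)},\qquad b_{g,k}=\sum_{S\text{ with }k\text{ edges}}\frac{(3/2)^k\,I_S}{|\mathrm{Aut}\,S|}.$$
Restricting the integral to $[0,1]^{k-2g}$ gives $I_S\geq e^{-k}$. Keeping only the edges of a spanning tree gives $I_S\leq2^k$. There are $2(6g-3)!/(12^g\,g!\,(3g-2)!)$ rooted cubic schemes \cite{WL}, and every scheme arises from a cubic one by contracting a set of edges. Hence
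$$b_{g,k}\leq C^gg^{2g}\quad\text{for all }k,\qquad b_{g,6g-3}\geq C^{-g}g^{2g}.$$
The first assertion follows. If $g\to\infty$ and $u\to0$, then for each $\varepsilon>0$ the terms with $k\leq(6-\varepsilon)g$ are negligible compared with the last one. For the other terms, $2k-2g$ lies between $(10-2\varepsilon)g$ and $10g$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ratio}]
It is enough to treat $m\leq n$, since replacing $n$ by $n+\lceil K/\delta\rceil$ multiplies $\delta$ by $1+o(1)$. Let $\Lambda$ have law proportional to $\ell c_g(\ell)\binom{2n}{n-\ell}$. By \eqref{eq:core},
$$\frac{t^mQ_g(m)}{t^nQ_g(n)}=(1+o(1))\,\E\Big[\frac{\beta^0_\Lambda(m)}{\beta^0_\Lambda(n)}\Big].$$
By \eqref{eq:beta}, the ratio in the expectation is at most $e^{2K}$ when $0\leq n-m\leq K/\delta$. It tends to $1$ if $\Lambda\sim\ell_0:=n\sqrt\delta$. It remains to show that $\Lambda/\ell_0\to1$ in probability.

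Let $u=2\sqrt\delta$, so that $u\ell_0=5g$, and let $\Lambda^*$ have law proportional to $c_g(\ell)e^{-u\ell}$. By Lemma \ref{lem:Gamma}, $\E[e^{(1-b)u\Lambda^*}]=b^{-5g}e^{o(g)}$. Chernoff's bound then provides, for each $\varepsilon>0$, a constant $c_\varepsilon>0$ such that eventually
$$\P(|\Lambda^*/\ell_0-1|>\varepsilon)\leq e^{-c_\varepsilon g}.$$
The density of $\Lambda$ with respect to $\Lambda^*$ is proportional to $\psi(\ell)=\ell e^{u\ell}\binom{2n}{n-\ell}$. For $\ell_0/2\leq\ell\leq2\ell_0$, Stirling's formula gives
$$\log\psi(\ell)=\text{const}-\tfrac52\,g\,(\ell/\ell_0-1)^2+o(g).$$
As $\psi$ is log-concave, its maximum is attained in this interval. We bound the normalizing constant from below by the contribution of $|\ell/\ell_0-1|\leq\varepsilon'$, and obtain
$$\P(|\Lambda/\ell_0-1|>\varepsilon)\leq\exp\big(-c_\varepsilon g+\tfrac52\varepsilon'^2g+o(g)\big).$$
This tends to $0$ if $\varepsilon'$ is small enough.
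\end{proof}

\subsection{Control of non-planar configurations}

Fix $M\geq1$. A quadrangulation with a boundary is called \emph{small} if it is planar and has size at most $M/\delta$. For $p_1,p_2\geq1$, let $N(p_1,p_2;m)$ be the total number of objects of the following two kinds:
\begin{itemize}
\item bipartite maps of genus $g-1$ with $m$ quadrangles and two further faces, each with a root, of degrees $2p_1$ and $2p_2$;
\item ordered pairs of quadrangulations with a boundary, \emph{neither of which is small}, with half-perimeters $p_1$ and $p_2$, total genus $g$ and total size $m$.
\end{itemize}
These are the objects left by a peeling step that cuts a handle or separates two parts that are not small. We normalize by setting
$$\mathsf N(p_1,p_2;m)=\frac{t^m\,N(p_1,p_2;m)}{h(p_1)\,h(p_2)\,t^nQ_g(n)} .$$
A \emph{block} is a set of $\lfloor1/\delta\rfloor$ consecutive integers. We write $\langle\cdot\rangle_I$ for the average over $m$ in a block $I$.

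\begin{proposition}\label{prop:nonplanar}
For each fixed $M$, and uniformly over blocks $I$ contained in a window,
$$\big\langle\mathsf N(1,1;m)\big\rangle_I\leq\Big(\frac CM+o(1)\Big)\,\delta^{3/2}.$$
\end{proposition}

We need two consequences of the recursion \eqref{eq:CC}. Set
$$D(m)=m^3Q_{g-1}(m)+\sum{}^{*}\,(k+1)(l+1)\,Q_{g_1}(k)\,Q_{g_2}(l).$$
The sum is over $k+l=m$ and $g_1+g_2=g$, and it omits the terms in which one factor has genus $0$ and size at most $1/\delta$.

\begin{lemma}\label{lem:D}
Uniformly over blocks $I$ contained in a window, we eventually have
$$\langle t^mD(m)\rangle_I\leq C\,n\sqrt\delta\ t^nQ_g(n).$$
\end{lemma}

\begin{proof}
Let $A(m)=(2m+1)12^{-m}Q_g(m)$. Define $\pi_1=2/3$ and $\pi_{k+2}=(2k+1)Q_0(k)12^{-k-1}$ for $k\geq0$. By \eqref{eq:BC} we have $\pi_j=O(j^{-3/2})$. Also $\sum_j\pi_j=1$, because $\sum_kQ_0(k)12^{-k}=4/3$ and $\sum_k(k+2)Q_0(k)12^{-k}=4$. In \eqref{eq:CC}, we move the omitted terms and the term in $Q_g(m-1)$ to the other side. This yields
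$$2\cdot12^{-m}D(m-2)\leq\frac{A(m)}{2m+1}+\sum_{j\geq1}\pi_j\Big(A(m)-\mathbf 1_{\{j\leq2+1/\delta\}}A(m-j)\Big).$$
Sum over $m\in I+2$, and let $A^*$ be the maximum of $A$ within distance $2/\delta$ of $I$. The differences telescope, so the $j$-th term contributes at most $C\pi_j\min(j,1/\delta)A^*$. The first term contributes at most $CA^*/(n\delta)\leq CA^*$. The total is at most $C\delta^{-1/2}A^*$. Finally, Proposition \ref{prop:ratio} gives $e^{-\delta m}A^*\leq Cn\,t^nQ_g(n)$ for all $m\in I$.
\end{proof}

\begin{lemma}\label{lem:genus}
There is a constant $C$ such that, for all $j\geq1$ and $m\geq Cj$,
$$Q_{j-1}(m)\leq C\,j^{1/2}m^{-5/2}\,Q_j(m).$$
\end{lemma}

\begin{proof}
Otherwise there would be a sequence $(m,j)$ with $j/m\to0$ along which $Q_{j-1}(m)/(j^{1/2}m^{-5/2}Q_j(m))$ tends to infinity. By \eqref{eq:BC}, $j$ cannot be bounded along a subsequence. So $j\to\infty$, and we may take this sequence as our $(n,g)$. Proposition \ref{prop:ratio}, applied in genus $g-1$, shows that $t^mQ_{g-1}(m)\sim t^nQ_{g-1}(n)$ uniformly on windows. Lemma \ref{lem:D} then gives $n^3Q_{g-1}(n)\leq Cn\sqrt\delta\,Q_g(n)$, a contradiction.
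\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonplanar}]
We split $N(1,1;m)$ into three parts.

\emph{Connected maps.} Closing the second $2$-gon produces a marked oriented edge, so there are $2(2m+1)Q_{g-1}(m)\leq Cn^{-2}D(m)$ of them. By Lemma \ref{lem:D}, their contribution is at most $C\sqrt\delta/n$. This is $o(\delta^{3/2})$, since $n\delta\to\infty$.

\emph{Pairs with both sizes larger than $M/\delta$.} Here $(k+1)(l+1)\geq Mm/(2\delta)$. By Lemma \ref{lem:D}, their contribution is at most $C\delta^{3/2}/M$.

\emph{Pairs in which one map has size $k\leq M/\delta$.} This map is not small, so its genus $j$ is positive. We apply Lemma \ref{lem:genus} $j$ times, and then Proposition \ref{prop:ratio}, to get
$$t^{m-k}Q_{g-j}(m-k)\leq2\,(C\delta^{5/2}g^{-2})^j\ t^nQ_g(n).$$
Next, $Q_j(k)$ vanishes for $k<2j$, and $(k+2-2j)/k\geq1/j$ otherwise. So \eqref{eq:Gamma} and Lemma \ref{lem:Gamma}, used with the parameter $b\delta$ for a constant $b\geq1$, give
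$$\sum_{k\leq M/\delta}t^kQ_j(k)\leq e^{bM}\sum_k\Big(\frac{e^{-b\delta}}{12}\Big)^kQ_j(k)\leq e^{bM}\,C^jj^{2j}\,(b\delta)^{-(5j-3)/2}.$$
The contribution of these pairs is therefore at most
$$4e^{bM}(b\delta)^{3/2}\sum_{j=1}^g\big(Cb^{-5/2}\big)^j\,(j/g)^{2j}.$$
Choose $b$ such that $Cb^{-5/2}\leq1/2$. The sum is then $O(g^{-2})$, and the contribution is $o(\delta^{3/2})$.
\end{proof}

\section{Quadrangulations with a mesoscopic boundary}\label{sec:boundary}

By \eqref{eq:Markovn} and \eqref{eq:Markov}, the ratio $\P(\fe\subset\bQ_{n,g})/\P(\fe\subset\bH_\delta)$ equals $f(p(\fe),n-|\fe|)$, where
$$f(p,m)=\frac{t^m\,W_g^p(m)}{h(p)\ t^nQ_g(n)},$$
and $f(p,m)=0$ for $m<0$. This section is devoted to the following theorem.

\begin{theorem}\label{th:boundary}
Uniformly on windows, $f(p,m)\to1$.
\end{theorem}

The case $p=1$ is Proposition \ref{prop:ratio}. To reach larger perimeters we use Tutte's decomposition. Removing the root edge of a map counted by $W_g^p(m)$ has one of three effects. It merges a quadrangle with the boundary, or it leaves two maps, or it leaves one map of genus $g-1$ with two boundaries. In the last two cases the half-perimeters add up to $p-1$.

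Write $\E_p$ for the expectation for the chain \eqref{eq:chain} started at $(p,0)$. If we keep only the first case and the pairs in which one map is planar, we get
\begin{equation}\label{eq:super}
f(p,m)\geq\E_p\big[f(P_1,m-V_1)\big].
\end{equation}
If instead we single out the pairs in which one map is small, all the remaining terms are counted by $N$. This gives
\begin{equation}\label{eq:sub}
f(p,m)\leq\E_p\big[f(P_1,m-V_1);\,V_1\leq M/\delta\big]+\sum_{p_1+p_2=p-1}\frac{\bar h(p_1)\,\bar h(p_2)}{\omega^2\,\bar h(p)}\ \mathsf N(p_1,p_2;m).
\end{equation}
From \eqref{eq:super}, optional stopping and Proposition \ref{prop:ratio}, we obtain, uniformly on windows,
\begin{equation}\label{eq:average}
\E\big[f(p,m-V_{T_p})\big]\leq f(1,m)=1+o(1).
\end{equation}
This only controls an average in $m$. The next lemma turns it into a pointwise bound.

\begin{lemma}\label{lem:convex}
There are convex functions $\tilde f_p:\mathbb R\to\mathbb R_+$ such that, uniformly on windows,
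$$f(p,m)=\tilde f_p(m)+o(1)\qquad\text{and}\qquad\tilde f_p(m)\leq1+o(1).$$
\end{lemma}

\begin{proof}
The denominator in \eqref{eq:coreb} is equivalent to $2n^2$ uniformly on windows. Hence
$$f(p,m)=(1+o(1))\sum_\ell\alpha_\ell\,\beta_\ell^p(m),$$
with coefficients $\alpha_\ell\geq0$ that do not depend on $m$. Let $\gamma=\min(g,1/\delta)^{1/2}$. Then $\gamma\to\infty$, $\gamma\delta\to0$ and $\gamma/g\to0$. We call $\ell$ \emph{low} if $(\ell+p/2)^2\leq\gamma\delta n^2$, and \emph{high} otherwise.

For low $\ell$, the logarithm of \eqref{eq:beta} varies by $O(\gamma/n)$ across a window. Summing over $O(1/\delta)$ steps produces an error $O(\gamma/g)=o(1)$. So $\beta_\ell^p(m)=(1+o(1))\beta_\ell^p(n)e^{\xi_\ell(m-n)}$ uniformly, where $e^{\xi_\ell}$ is the value of \eqref{eq:beta} at $m=n$. We define the convex function
$$\tilde f_p(x)=\sum_{\ell\text{ low}}\alpha_\ell\,\beta^p_\ell(n)\,e^{\xi_\ell(x-n)}.$$

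For high $\ell$, \eqref{eq:beta} gives $\beta_\ell^p(m+1)\geq e^{\gamma\delta/2}\beta_\ell^p(m)$ on windows. By Lemma \ref{lem:chain}(i), we can choose $K_0$ such that $\P(V_{T_p}\leq K_0/\delta)\geq1/2$ for all $p$ in the window. Apply \eqref{eq:average} at the point $m+\lceil(K_0+1)/\delta\rceil$. It shows that the high terms contribute $O(e^{-\gamma/2})$ to $f(p,m)$. Thus $f(p,m)=(1+o(1))\tilde f_p(m)+o(1)$.

Now fix $K_1$, let $E=\{V_{T_p}\leq K_1/\delta\}$, and let $\bar v=\E[V_{T_p}\mid E]$. By Jensen's inequality and \eqref{eq:average},
$$\P(E)\,\tilde f_p(m-\bar v)\leq\E\big[\tilde f_p(m-V_{T_p});E\big]\leq1+o(1).$$
This holds uniformly on every window. By convexity, the same bound holds between consecutive points $m-\bar v$. Finally, $\P(E)$ is uniformly close to $1$ when $K_1$ is large, by Lemma \ref{lem:chain}(i). Both assertions follow.
\end{proof}

We also need to extend Proposition \ref{prop:nonplanar} to longer boundaries.

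\begin{lemma}\label{lem:N}
For every $L>0$ there is a constant $C_L$ such that the following holds for each fixed $M\geq C_L$. Uniformly over $p_1,p_2\leq L/\sqrt\delta$ and over blocks $I$ contained in a window, we eventually have
$$\big\langle\mathsf N(p_1,p_2;m)\big\rangle_I\leq C_L\,\delta^{3/2}/M .$$
\end{lemma}

\begin{proof}
Take an object counted by $N$. We can modify its first boundary by adding a root edge which either cuts off a quadrangle, or attaches a small map on the left or on the right. The result is again counted by $N$, because a map that is not small remains so. These operations are injective. Their images are disjoint, because a small map cannot be confused with the part that is not small or that carries the second boundary. Consequently,
$$\mathsf N(p_1,p_2;m)\geq\E_{p_1}\big[\mathsf N(P_1,p_2;m-V_1);\,V_1\leq M/\delta\big],$$
and the same holds for the second boundary. Let $U$ be the sum of independent copies of $V_{T_{p_1}}$ and $V_{T_{p_2}}$. Iterating these inequalities gives
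$$\mathsf N(1,1;m)\geq\E\big[\mathsf N(p_1,p_2;m-U);\,U\leq M/\delta\big].$$
By Lemma \ref{lem:chain}(i), there is $K_0$, depending only on $L$, such that $\P(U\leq K_0/\delta)\geq1/2$. Assume $M\geq K_0$, and sum the last display over the integers of $I'=I+[0,K_0/\delta]$. We obtain
$$\sum_{m\in I}\mathsf N(p_1,p_2;m)\leq2\sum_{m\in I'}\mathsf N(1,1;m).$$
The set $I'$ is covered by at most $K_0+3$ blocks, so Proposition \ref{prop:nonplanar} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:boundary}]
By Lemma \ref{lem:convex}, only the lower bound remains. Fix $L$, let $p\leq L/\sqrt\delta$, and take $M$ large. We stop the chain at
$$\sigma=T_p\wedge\inf\{k:V_k>M/\delta\}.$$
Let $I$ be the block starting at $n$. For $m\in I$, iterating \eqref{eq:sub} up to time $\sigma$ gives
\begin{align*}
f(1,m)\leq{}&\E\big[f(P_\sigma,m-V_\sigma);\,V_\sigma\leq2M/\delta\big]\\
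&+\sum_{k\geq0}\E\Big[\mathbf 1_{\{k<\sigma\}}\sum_{p_1+p_2=P_k-1}\frac{\bar h(p_1)\bar h(p_2)}{\omega^2\,\bar h(P_k)}\,\mathsf N(p_1,p_2;m-V_k)\Big].
\end{align*}
We average over $m\in I$. On $\{k<\sigma\}$ we have $P_k<p$, and $I-V_k$ is a block contained in a fixed window. By Lemmas \ref{lem:N} and \ref{lem:chain}(iii), the average of the second line is at most
$$\frac{C_L\,\delta^{3/2}}M\sum_{q<p}\ \sum_{p_1+p_2=q-1}2\,\bar h(p_1)\,\bar h(p_2)\leq\frac{C\,C_L\,\delta^{3/2}p^3}M\leq\frac{C\,C_LL^3}M .$$
In the first line, either $P_\sigma=p$ or $V_{T_p}>M/\delta$. By Lemma \ref{lem:convex}, this line is at most
$$\max_{|m'-n|\leq2M/\delta}\tilde f_p(m')+\P(V_{T_p}>M/\delta)+o(1).$$
Now fix $\varepsilon>0$. Since $f(1,m)\to1$, Lemma \ref{lem:chain}(i) allows us to choose $M$, depending only on $L$ and $\varepsilon$, with the following property. Eventually, for each $p\leq L/\sqrt\delta$, there is $m'$ with $|m'-n|\leq2M/\delta$ and $\tilde f_p(m')\geq1-\varepsilon$. For $m$ in any given window, convexity and the upper bound of Lemma \ref{lem:convex} give
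$$\tilde f_p(m)\geq2\tilde f_p(m')-\tilde f_p(2m'-m)\geq1-2\varepsilon-o(1).$$
Since $\varepsilon$ is arbitrary, the theorem is proved.
\end{proof}

\section{Scaling limits in high genus}\label{sec:final}

We can now compare the two maps. For a rooted map $q$, let $\mathrm{Ball}_k(q)$ be the rooted map formed by the vertices at distance at most $k$ from the root vertex and the edges between them.

\begin{theorem}\label{th:TV}
Assume that $g\to\infty$ and $g/n\to0$, and let $\delta=5g/(2n)$. For every $r>0$, with $k=\lceil r\delta^{-1/4}\rceil$, we have
$$d_{\rm TV}\big(\mathrm{Ball}_k(\bQ_{n,g}),\ \mathrm{Ball}_k(\bH_\delta)\big)\longrightarrow0 .$$
\end{theorem}

\begin{proof}
We explore $\bH_\delta$ by always peeling an edge incident to a vertex of the hole at minimal distance from the root vertex, with a deterministic rule for ties. We stop when all the vertices of the hole are at distance at least $k+1$, and call $\mathbf e$ the explored map at that time. Each step uses an edge incident to a vertex at distance at most $k$, so the exploration does stop. Everything it reveals lies in $B_{k+1}^\bullet(\bH_\delta)$.

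By Proposition \ref{prop:scaling}, the variables $\delta|\mathbf e|$ are tight. If $p(\mathbf e)\geq p$, then $V_{T_p}\leq|\mathbf e|$. So, by Lemma \ref{lem:chain}(ii), the variables $\sqrt\delta\,p(\mathbf e)$ are tight as well. Given $\varepsilon>0$, we can thus choose $K$ with the following property. The set $\mathcal E$ of possible outcomes $\fe$ with $|\fe|\leq K/\delta$ and $p(\fe)\leq K/\sqrt\delta$ eventually satisfies $\P(\mathbf e\in\mathcal E)\geq1-\varepsilon$.

We run the same exploration in $\bQ_{n,g}$. When the filling splits into two maps of which one is planar, we reveal the planar one. At any other gluing step we abort. For $\fe\in\mathcal E$, and for either map $q$, an induction on the steps shows that the outcome is $\fe$ if and only if $\fe\subset q$. These events are therefore disjoint, and on each of them $\mathrm{Ball}_k(q)=\mathrm{Ball}_k(\fe)$. By Theorem \ref{th:boundary},
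$$\P(\fe\subset\bQ_{n,g})=(1+o(1))\,\P(\fe\subset\bH_\delta)$$
uniformly in $\fe\in\mathcal E$. Hence the total variation distance is at most $\varepsilon+o(1)$.
\end{proof}

\begin{theorem}\label{th:main}
If $g\to\infty$ and $g/n\to0$, then $\Theta_{4n/(5g)}(\bQ_{n,g})$ converges in distribution to $\cP^h$ for the local GHP topology.
\end{theorem}

\begin{proof}
We have $4n/(5g)=2/\delta$. The distances between points of a ball are determined by the ball of twice the radius. The result thus follows from Theorem \ref{th:TV} and Proposition \ref{prop:scaling}.
\end{proof}

Finally, let $\mathbf S_g$ be the Brownian surface of genus $g$ and area $5g/4$. It is obtained from the unit-area surface of \cite{BM} by multiplying distances by $(5g/4)^{1/4}$ and the measure by $5g/4$. We point it according to its normalized volume measure.

\begin{corollary}\label{cor:surfaces}
As $g\to\infty$, the space $\mathbf S_g$ converges in distribution to $\cP^h$ for the local GHP topology.
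\end{corollary}

\begin{proof}
Fix $g$ and let $n\to\infty$. By \cite[Theorem 1.1]{BM}, the space $\Theta_{4n/(5g)}(\bQ_{n,g})$, pointed at a uniform vertex, converges in distribution to $\mathbf S_g$. The same is true when it is pointed at the root. Indeed, a uniform edge and a uniform vertex can be coupled to be at bounded distance with probability tending to one \cite[Section 2.3]{Cha19}.

Choose $n_g\geq g^2$ so large that the law of $\Theta_{4n_g/(5g)}(\bQ_{n_g,g})$ is within $1/g$ of that of $\mathbf S_g$, for a distance that metrizes convergence in distribution. Theorem \ref{th:main}, applied to the sequence $(n_g,g)$, concludes the proof.
\end{proof}

\end{document}
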